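\documentclass[12pt]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{example}{Example}[section]

\newcommand{\ba}{\mathbf{A}}
\newcommand{\bc}{\mathbf{C}}
\newcommand{\bp}{\mathbf{P}}
\newcommand{\bq}{\mathbf{Q}}
\newcommand{\bz}{\mathbf{Z}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\cu}{\mathcal{U}}
\newcommand{\F}{\mathrm{F}}
\renewcommand{\H}{\mathrm{H}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\W}{\mathrm{W}}
\newcommand{\X}{\mathrm{X}}
\newcommand{\Y}{\mathrm{Y}}
\newcommand{\Z}{\mathrm{Z}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\cores}{\operatorname{cor}}
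\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title{\Large\textbf{Stable irrationality of the Fano schemes of a hypersurface}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Fano scheme $\F$ of $r$-planes on a very general complex hypersurface of dimension $d$ and degree $e$. We show that for $e\geqslant 4$, $\F$ is stably irrational whenever it has positive dimension. The same holds for cubics with $d\leqslant 2^{r}+5r-1$, and in particular for the lines on cubic fivefolds and sixfolds.
\end{abstract}

\section{Introduction}

Fix a very general complex hypersurface $\X\subset\bp^{d+1}$ of degree $e\geqslant 3$ and an integer $r\geqslant 1$. The $r$-planes contained in $\X$ are parametrised by the Fano scheme $\F=\F_{r}(\X)$, a smooth projective scheme with canonical sheaf
\begin{equation}\label{eq:canonical}
\omega_{\F}=\co_{\F}\left(\tbinom{e+r}{r+1}-d-2\right).
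\end{equation}
For given $e$ and $r$, it is therefore a Fano manifold as soon as
\begin{equation}\label{eq:fano}
d+1\geqslant\binom{e+r}{r+1}.
\end{equation}
The biregular geometry of these manifolds is well studied \cite{AlK, DeM}. For lines on a cubic, (\ref{eq:fano}) reads $d\geqslant 5$, and in this range Stark \cite{Sta} proves that $\F$ and $\X$ have the same deformations. Much less is known about their birational geometry. We are not aware of a case of (\ref{eq:fano}) with $e\geqslant 3$ in which it had been decided whether $\F$ is stably rational.

In this paper, we settle this question for all $d$ and $r$ when $e\geqslant 4$, and for all $r\geqslant\log_{2}d$ when $e=3$.

\begin{theorem*}
Let $\X$ be a very general hypersurface of dimension $d$ and degree $e\geqslant 3$, and suppose that $\F=\F_{r}(\X)$ has positive dimension. If $e=3$, assume that $d\leqslant 2^{r}+5r-1$. Then no odd multiple of the diagonal of $\F$ decomposes. In particular, $\F$ is neither stably nor retract rational, and it has no unirational parametrisation of odd degree.
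\end{theorem*}

For lines on a cubic this covers $d\leqslant 6$. The case $d\geqslant 7$ remains open.

The proof never examines a degeneration of $\F$. We construct an $r$-plane on $\X$, defined over a large field $L$, whose class in $\CH_{r}(\X_{L})/2$ differs from that of every complex $r$-plane. It is detected by a chain of homomorphisms
\begin{equation*}
\CH_{0}(\F_{L})\rightarrow\CH_{r}(\X_{L})\rightarrow\CH_{r}(\W_{r,\kappa})\xleftarrow{\sim}\CH_{0}(\W_{\kappa})\rightarrow\H^{m}(\kappa,\bz/2).
\end{equation*}
Here $\kappa$ is the residue field of a valuation on $L$, $\W$ is a bundle of affine quadrics over a torus of dimension $m$, and $\W_{r}$ is obtained from $\W$ by adding $r$ hyperbolic planes. The second arrow comes from a degeneration of an open subset of $\X$ to $\W_{r}$.

The difficulty is that the degree of the equation of $\W$ grows with $d$, while $e$ is fixed. We introduce the monomials $p$ that we need one at a time. For each of them we add a variable $x$ and a polynomial of degree at most $e$ which equals $\ell\cdot(x-p)^{2}$ modulo the relations imposed so far, for some monomial $\ell$. If these polynomials are weighted by suitable powers of the degeneration parameter, then each of them imposes the relation $x=p$ in the limit, at the cost of one more term $\ell u^{2}$ in the equation of $\W$.

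Let us explain what we owe to earlier work. The specialisation of Chow groups as an obstruction to stable rationality is due to Voisin \cite{Voi} and Colliot-Th\'el\`ene and Pirutka \cite{CTP}; for its use on open varieties see Lange and Schreieder \cite{LaS}. Symbols on quadric bundles go back to Colliot-Th\'el\`ene and Ojanguren \cite{CTO} and Hassett, Pirutka, and Tschinkel \cite{HPT}. The shape of the equation of $\W$, and the argument that its symbol is nonzero, are adapted from Schreieder \cite{Sch}. For the hypersurface $\X$ itself, stable irrationality in every dimension was recently proved by Hotchkiss \cite{Hot} for $e\geqslant 5$, and by B\"ohning, von Bothmer, Pirutka, and Zhang \cite{BBPZ} for $e=4$. Liang and Xu \cite{LiX} extend these theorems to complete intersections in products of projective spaces. Our proof does not use these three results. For lines on cubics, it is closely related to the stable irrationality of complete intersections of type $(2,3)$ in dimensions three and four \cite{HaT, NiO, Ska}; see Example \ref{sixfold}.

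\section{Auxiliary results}

\subsection{Fano schemes}

We call a complex hypersurface very general if it has an equation whose coefficients are algebraically independent over $\bq$. We use the following result \cite[Th\'eor\`eme 2.1]{DeM}; formula (\ref{eq:canonical}) then follows by adjunction.

\begin{theorem}[Debarre-Manivel]\label{DM}
Let $\X$ be a general hypersurface of dimension $d$ and degree $e\geqslant 3$, and put $\delta=(r+1)(d+1-r)-\binom{e+r}{r}$. Then $\F_{r}(\X)$ is empty if $\delta<0$, smooth of dimension $\delta$ if $\delta\geqslant 0$, and connected if $\delta>0$.
\end{theorem}

To deform planes along with a hypersurface, we rely on the main result of \cite{HoL}.

\begin{theorem}[Hochster-Laksov]\label{HL}
Let $q_{1},\ldots,q_{s}$ be general forms of degree $n\geqslant 2$ in $N$ variables. If $sN\geqslant\binom{n+N}{n+1}$, then every form of degree $n+1$ lies in the ideal $(q_{1},\ldots,q_{s})$.
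\end{theorem}

\subsection{Chow groups}

Let $\F$ be a smooth projective complex variety of dimension $\delta>0$, and let $n\geqslant 1$. We say that $n\Delta_{\F}$ decomposes if it is rationally equivalent to $\F\times\gamma+\Gamma$, where $\gamma$ is a zero-cycle and $\Gamma$ is supported on $D\times\F$ for a proper closed subset $D$. For the following standard facts we refer to \cite{BlS}, \cite[\S 1]{CTP}, and \cite[\S 1]{ChL}.

\begin{lemma}\label{diagonal}
(i) If $n\Delta_{\F}$ decomposes, then $\H^{0}(\omega_{\F})=0$, and $n$ annihilates the classes of degree zero in $\CH_{0}(\F_{L})$ for every field extension $L/\bc$. \\
(ii) If $\F$ is stably or retract rational, then $\Delta_{\F}$ decomposes. \\
(iii) If there is a dominant rational map $\bp^{\delta}\dashrightarrow\F$ of degree $n$, then $n\Delta_{\F}$ decomposes.
\end{lemma}

For a scheme $\cu$ of finite type over $\kappa[[t]]$, not necessarily proper, there is a specialisation homomorphism
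\begin{equation}\label{eq:sp}
\CH_{r}(\cu_{\kappa((t))})\rightarrow\CH_{r}(\cu_{\kappa}),
\end{equation}
which takes a subvariety to the special fibre of its closure \cite[\S 20.3]{Ful}. We also need an analogue of Kn\"orrer periodicity \cite{Kno} for Chow groups.

\begin{lemma}\label{periodicity}
Let $S$ be a smooth variety over a field with $\CH_{j}(S)=\CH_{j+1}(S)=0$, and let $\varphi$ be a nonzero regular function on $S$. Put $\Z=\Z(\varphi)$ and $\Z'=\Z(\varphi+\beta v)\subset S\times\ba^{2}$, where $\beta,v$ are the coordinates of $\ba^{2}$. Then
\begin{equation*}
\CH_{j}(\Z)\rightarrow\CH_{j+1}(\Z'),\quad [V]\mapsto[V\times\{v=0\}]
\end{equation*}
is an isomorphism.
\end{lemma}

\begin{proof}
The blow-up $B$ of $S\times\ba^{1}$ along the regularly embedded subscheme $\Z(\varphi,v)$ is given by $\beta_{0}\varphi+\beta v=0$ in $S\times\ba^{1}\times\bp^{1}$. It contains $\Z'$ as the complement of $\Z(\beta_{0})\simeq S$, and so $\CH_{j+1}(B)=\CH_{j+1}(\Z')$. The exceptional divisor is $\Z\times\bp^{1}$, and the blow-up formula \cite[Proposition 6.7]{Ful} gives
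\begin{equation*}
\CH_{j+1}(B)=\CH_{j+1}(S\times\ba^{1})\oplus\CH_{j}(\Z),
\end{equation*}
where the second summand is embedded by $[V]\mapsto[V\times\bp^{1}]$. The first summand is $\CH_{j}(S)=0$.
\end{proof}

\subsection{Symbols}

Let $k$ be an algebraically closed field of characteristic zero. For a field $E\supset k$, we write $\H^{m}(E)=\H^{m}(E,\bz/2)$, and $(z_{1},\ldots,z_{m})\in\H^{m}(E)$ for the symbol of $z_{1},\ldots,z_{m}\in E^{\times}$. As $-1$ is a square, the symbol is alternating. It vanishes if the Pfister form $\langle 1,z_{1}\rangle\otimes\cdots\otimes\langle 1,z_{m}\rangle$ is isotropic \cite{ElL}.

We fix $m\geqslant 2$, and denote by $\M\simeq\bz^{m}$ the group of Laurent monomials in $z_{1},\ldots,z_{m}$. The \emph{class} of a monomial is its class modulo the squares in $\M$.

\begin{lemma}\label{nocancel}
Let $E\supset k$ be complete for a discrete valuation $\nu$ which is trivial on $k$. Evaluate Laurent polynomials at elements $z_{1},\ldots,z_{m}\in E^{\times}$ with $(z_{1},\ldots,z_{m})\neq 0$. \\
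(i) If $\ell_{0},\ldots,\ell_{\rho}\in\M$ have distinct classes, then for all $u_{0},\ldots,u_{\rho}\in E$ we have
\begin{equation*}
\nu\Big(\sum\ell_{j}u_{j}^{2}\Big)=\min\nu(\ell_{j}u_{j}^{2}).
\end{equation*}
(ii) If $\nu$ is nontrivial on $\M$, then the valuation of any nonzero $h\in k[\M]$ is the minimum of the valuations of its monomials.
\end{lemma}

\begin{proof}
(i) The form $\langle\ell_{0},\ldots,\ell_{\rho}\rangle$ is a subform of the Pfister form, and hence anisotropic. We may assume that the minimum is finite and attained at $j=0$. Write the sum as $\eta\ell_{0}u_{0}^{2}$. If $\nu(\eta)>0$, then $1-\eta$ is a nonzero square, and
\begin{equation*}
(1-\eta)\ell_{0}u_{0}^{2}+\sum_{j\geqslant 1}\ell_{j}u_{j}^{2}=0
\end{equation*}
contradicts anisotropy.

(ii) A change of basis of $\M$ does not change the symbol, so we may assume that $z_{2},\ldots,z_{m}$ generate the kernel of $\nu:\M\rightarrow\bz$. The symbol $(z_{2},\ldots,z_{m})$ is nonzero. Since $E$ is complete, so is the symbol of the residues of $z_{2},\ldots,z_{m}$. These residues are therefore algebraically independent over $k$, because $\H^{m-1}$ vanishes on fields of transcendence degree less than $m-1$ over $k$. The terms of $h$ of minimal valuation add up to a monomial times a nonzero Laurent polynomial in $z_{2},\ldots,z_{m}$, and this polynomial has nonzero residue.
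\end{proof}

\section{The quadric bundle $\W$}

\subsection{Definition}

From now on, we work with the fields of Puiseux series
\begin{equation*}
k=\bigcup_{n}\bc((\varepsilon^{1/n}))\quad\mathrm{and}\quad\kappa=\bigcup_{n}\bc(\zeta_{1},\ldots,\zeta_{m})((\varepsilon^{1/n})),
\end{equation*}
where the $\zeta_{i}$ are indeterminates. A \emph{datum} consists of monomials $\ell_{1},\ldots,\ell_{\rho},g\in\M$, with $\rho\geqslant 1$, and a Laurent polynomial $h\in\bz[\M]$, such that:
\begin{itemize}
\item[(D1)] the classes of $1,\ell_{1},\ldots,\ell_{\rho}$ are distinct;
\item[(D2)] $g$ and $\ell_{1}$ have the same class;
\item[(D3)] for every nonzero homomorphism $\nu:\M\rightarrow\bz$, some monomial $p$ of $h$ satisfies $2\nu(p)<\nu(g)$.
\end{itemize}
The last condition says that $g$ is an interior point of the Newton polytope of $h^{2}$. Let $\T=\operatorname{Spec}k[\M]$, put
\begin{equation*}
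\varphi=\sum_{j=1}^{\rho}\ell_{j}u_{j}^{2}+\varepsilon h^{2}-g,
\end{equation*}
and define
\begin{equation*}
\W=\Z(\varphi)\subset\T\times\ba^{\rho},\qquad\W_{r}=\Z\Big(\varphi+\sum_{i=1}^{r}\beta_{i}v_{i}\Big)\subset\T\times\ba^{\rho+2r}.
\end{equation*}
A point $w$ of $\W$ with values in a field $E\supset k$ has a symbol
\begin{equation*}
\alpha(w)=(z_{1}(w),\ldots,z_{m}(w))\in\H^{m}(E).
\end{equation*}

\begin{lemma}\label{point}
There is a point $w_{0}\in\W(\kappa)$ with $z=\zeta$, $u_{1}\neq 0$, and $u_{2}=\cdots=u_{\rho}=0$. It satisfies $\alpha(w_{0})\neq 0$.
\end{lemma}

\begin{proof}
We have to solve $u_{1}^{2}=(g/\ell_{1})(1-\varepsilon h^{2}/g)$ at $z=\zeta$, which is possible in $\bc(\zeta)[[\varepsilon]]$ by (D2). The symbol $(\zeta_{1},\ldots,\zeta_{m})$ is nonzero over $\bc(\zeta)$, as one sees by taking successive residues. It stays nonzero over each of the fields $\bc(\zeta)((\varepsilon^{1/n}))$, and hence over their union.
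\end{proof}

\subsection{Cycles on $\W$ and $\W_{r}$}

Although $\W$ is affine, its points with nonzero symbol satisfy the valuative criterion of properness.

\begin{lemma}\label{proper}
Let $(E,\nu)$ be as in Lemma \ref{nocancel}. If $w\in\W(E)$ and $\alpha(w)\neq 0$, then all the functions $z_{i}^{\pm 1}$ and $u_{j}$ have nonnegative valuation at $w$.
\end{lemma}

\begin{proof}
At $w$ we have $g=\varepsilon h^{2}+\sum\ell_{j}u_{j}^{2}$, and $\varepsilon$ is a square in $k$. By (D1) and Lemma \ref{nocancel} (i),
\begin{equation*}
\nu(g)\leqslant 2\nu(h)\quad\mathrm{and}\quad\nu(g)\leqslant\nu(\ell_{j})+2\nu(u_{j}).
\end{equation*}
By (D3) and Lemma \ref{nocancel} (ii), the first inequality forces $\nu$ to be trivial on $\M$. The second one then gives $\nu(u_{j})\geqslant 0$.
\end{proof}

\begin{proposition}\label{invariant}
Sending a closed point $w$ to $\cores_{\kappa(w)/\kappa}\alpha(w)$ defines a homomorphism $\CH_{0}(\W_{\kappa})\rightarrow\H^{m}(\kappa)$.
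\end{proposition}

\begin{proof}
Let $C$ be the normalisation of an integral closed curve in $\W_{\kappa}$, let $\overline{C}$ be its regular completion, and let $\psi\in\kappa(C)^{\times}$. By the projection formula, we have to show that
\begin{equation}\label{eq:weil}
\sum_{s\in C}\ord_{s}(\psi)\cores_{\kappa(s)/\kappa}\alpha(s)=0.
\end{equation}
Consider the residues $\partial_{s}\omega$ of $\omega=(\psi,z_{1},\ldots,z_{m})\in\H^{m+1}(\kappa(C))$. For $s\in C$, we have $\partial_{s}\omega=\ord_{s}(\psi)\alpha(s)$. At a point $s\in\overline{C}\setminus C$, one of the functions $z_{i}^{\pm 1},u_{j}$ has a pole. By Lemma \ref{proper}, $(z_{1},\ldots,z_{m})$ then vanishes over the completion of $\kappa(C)$ at $s$, and so $\partial_{s}\omega=0$. Hence (\ref{eq:weil}) is the reciprocity law $\sum_{s\in\overline{C}}\cores_{\kappa(s)/\kappa}\partial_{s}\omega=0$ \cite[Proposition 2.2]{Ros}.
\end{proof}

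For $w\in\W(\kappa)$, let $\Pi_{w}\subset\W_{r,\kappa}$ be the affine $r$-space $\{w\}\times\{v_{1}=\cdots=v_{r}=0\}$.

\begin{corollary}\label{theta}
There is a homomorphism $\theta:\CH_{r}(\W_{r,\kappa})\rightarrow\H^{m}(\kappa)$ which vanishes on all cycles defined over $k$, and satisfies $\theta(\Pi_{w_{0}})\neq 0$.
\end{corollary}

\begin{proof}
The variety $\T\times\ba^{\rho+2j}$ is open in an affine space of dimension greater than $j+1$. We can thus apply Lemma \ref{periodicity} to it for $j=0,\ldots,r-1$. This gives isomorphisms $\CH_{0}(\W)\simeq\CH_{r}(\W_{r})$ over $k$ and over $\kappa$, which are compatible with extension of scalars and take $[w]$ to $[\Pi_{w}]$. Define $\theta$ by Proposition \ref{invariant}. The symbol of a $k$-point is zero, while $\alpha(w_{0})\neq 0$ by Lemma \ref{point}.
\end{proof}

\section{Degenerations of $\X$}

\subsection{Realisations of a datum}

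Consider an affine space with coordinates
\begin{equation*}
z_{1},\ldots,z_{m},\quad y_{1},\ldots,y_{r},\quad x_{1},\ldots,x_{\rho},\quad b_{1},\ldots,b_{r}.
\end{equation*}
We assign to the variables $y_{i}$ and $x_{j}$ values $\bar{y}_{i},\bar{x}_{j}\in\M\cup\{0\}$. Every polynomial in $z,y,x$ then has a value in $k[\M]$, obtained by substitution. Let $A_{j}\subset\M$ be the set of nonzero elements among
\begin{equation*}
1,\quad z_{1},\ldots,z_{m},\quad\bar{y}_{1},\ldots,\bar{y}_{r},\quad\bar{x}_{1},\ldots,\bar{x}_{j},
\end{equation*}
and let $A_{j}^{n}$ be the set of products of $n$ elements of $A_{j}$, repetitions allowed. We say that the values form a \emph{realisation of type $(d,e,r)$} of the datum if $d+1=m+\rho+2r$ and:
\begin{itemize}
\item[(R1)] for each $i$ there is a monomial $\mu_{i}\in k[z]$ of degree at most $e-2$ such that $\mu_{i}\bar{y}_{i}$ lies in $k[z]$ and has degree at most $e-1$;
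\item[(R2)] $\ell_{j}\in A_{j-1}^{e-2}$, and if $\bar{x}_{j}\neq 0$, then $\ell_{j}\bar{x}_{j}\in A_{j-1}^{e-1}$ and $\ell_{j}\bar{x}_{j}^{2}\in A_{j-1}^{e}$;
\item[(R3)] $g$ and the monomials of $h^{2}$ lie in $A_{\rho}^{e}$;
\item[(R4)] if $e\geqslant 4$, the set $J=\{j\geqslant 2\mid\bar{x}_{j}=0\}$ satisfies $(r+1)|J|\geqslant\binom{e+r}{r}$; if $e=3$, then $r\rho\geqslant\binom{r+2}{3}$.
\end{itemize}
Condition (R4) will only be used in Section 5.

Suppose that a realisation is given. By (R2), there are polynomials $B_{j},C_{j},D_{j}$ in $z,y,x_{1},\ldots,x_{j-1}$, of degrees at most $e-2$, $e-1$, $e$, with values $\ell_{j}$, $\ell_{j}\bar{x}_{j}$, $\ell_{j}\bar{x}_{j}^{2}$. By (R3), there is a polynomial $G$ in $z,y,x$ of degree at most $e$ with value $\varepsilon h^{2}-g$. Put $n_{j}=3^{\rho-j}$ for $0\leqslant j\leqslant\rho$. Over $K=k((t))$ we define
\begin{equation}\label{eq:f0}
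\Phi=G+\sum_{j=1}^{\rho}t^{-2n_{j}}(B_{j}x_{j}^{2}-2C_{j}x_{j}+D_{j}),\qquad f_{0}=\Phi+\sum_{i=1}^{r}b_{i}(\mu_{i}y_{i}-\mu_{i}\bar{y}_{i}).
\end{equation}
These are polynomials of degree at most $e$. The substitution
\begin{equation}\label{eq:subst}
x_{j}=\bar{x}_{j}+t^{n_{j}}u_{j},\qquad y_{i}=\bar{y}_{i}+t^{n_{0}}v_{i},\qquad b_{i}=t^{-n_{0}}\mu_{i}^{-1}\beta_{i}
\end{equation}
identifies the open subset $z_{1}\cdots z_{m}\neq 0$ of $\ba^{d+1}_{K}$ with $(\T\times\ba^{\rho+2r})_{K}$.

\begin{proposition}\label{degeneration}
Let $f$ be a polynomial of degree at most $e$ over $K$, such that all coefficients of $f-f_{0}$ have $t$-adic valuation greater than $en_{0}$. After the substitution (\ref{eq:subst}), $f$ has coefficients in $k[[t]]$, and the special fibre of
\begin{equation*}
\cu=\Z(f)\subset(\T\times\ba^{\rho+2r})_{k[[t]]}
\end{equation*}
is $\W_{r}$.
\end{proposition}

\begin{proof}
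The variables $y_{1},\ldots,y_{r},x_{1},\ldots,x_{j-1}$ are congruent to their values modulo $t^{n_{j-1}}=t^{3n_{j}}$. Therefore
\begin{equation*}
B_{j}x_{j}^{2}-2C_{j}x_{j}+D_{j}\equiv\ell_{j}(x_{j}-\bar{x}_{j})^{2}=t^{2n_{j}}\ell_{j}u_{j}^{2}\pmod{t^{3n_{j}}}.
\end{equation*}
Similarly $G\equiv\varepsilon h^{2}-g$ modulo $t$, and so
\begin{equation}\label{eq:Phi}
\Phi\equiv\varphi\pmod{t}.
\end{equation}
The last sum in (\ref{eq:f0}) becomes $\sum\beta_{i}v_{i}$. Finally, a monomial of degree at most $e$ acquires a pole of order at most $en_{0}$ in $t$, so that $f-f_{0}$ becomes divisible by $t$.
\end{proof}

In the two constructions below, we describe $\bar{x}_{j}$ and $\ell_{j}$ by listing the pairs $(\bar{x}_{j},\ell_{j})$ in order.

\subsection{Degree at least four}

\begin{proposition}\label{quartic}
If $e\geqslant 4$ and (\ref{eq:fano}) holds, then some datum has a realisation of type $(d,e,r)$.
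\end{proposition}

\begin{proof}
We put
\begin{equation*}
\lambda=\left\lceil\frac{1}{r+1}\binom{e+r}{r}\right\rceil,\quad n=d+1-2r,\quad m=\left\lfloor\frac{n+4-\lambda}{3}\right\rfloor,\quad\rho=n-m.
\end{equation*}
Then $2m-4+\lambda\leqslant\rho\leqslant 2m-2+\lambda$. We first show that
\begin{equation}\label{eq:count}
m\geqslant 3\quad\mathrm{and}\quad\lambda\leqslant\binom{m}{2}.
\end{equation}
Since $\binom{e+r}{r+1}=\frac{e}{r+1}\binom{e+r}{r}$, condition (\ref{eq:fano}) gives $d+1\geqslant 4\lambda-3$. Moreover
\begin{equation*}
\lambda\geqslant\frac{(r+2)(r+3)(r+4)}{24}>2r.
\end{equation*}
Hence $n\geqslant 3\lambda-2$ and $3m\geqslant 2\lambda$. If $\lambda\geqslant 5$, it follows that $m\geqslant 4$ and $\lambda\leqslant 3m/2\leqslant\binom{m}{2}$. If $\lambda\leqslant 4$, then $r=1$ and there are two cases. For $\lambda=3$ we have $n\geqslant 8$ and $m\geqslant 3$. For $\lambda=4$ we have $e\geqslant 6$, $n\geqslant 19$, and $m\geqslant 6$. This proves (\ref{eq:count}).

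Write $p_{i}=z_{i}z_{i+1}$. We take $\bar{y}_{1}=p_{1}$ and $\bar{y}_{i}=0$ for $i\geqslant 2$, so that (R1) holds with $\mu_{i}=1$. The first $2m-4$ pairs are
\begin{equation*}
(p_{i},z_{i-1})\quad(2\leqslant i\leqslant m-1),\qquad\text{followed by}\qquad(z_{i}^{-1},p_{i-1}p_{i})\quad(2\leqslant i\leqslant m-1).
\end{equation*}
They satisfy (R2), in view of the identities
\begin{align*}
z_{i-1}\cdot p_{i}&=p_{i-1}z_{i+1}, & z_{i-1}\cdot p_{i}^{2}&=p_{i-1}z_{i}z_{i+1}^{2},\\
p_{i-1}p_{i}\cdot z_{i}^{-1}&=z_{i-1}p_{i}, & p_{i-1}p_{i}\cdot z_{i}^{-2}&=z_{i-1}z_{i+1}.
\end{align*}
Now consider the $\binom{m}{2}+2m-2$ monomials
\begin{equation*}
z_{i}\quad(1\leqslant i\leqslant m),\qquad z_{i}z_{i'}\quad(1\leqslant i<i'\leqslant m),\qquad p_{1}z_{i}\quad(3\leqslant i\leqslant m).
\end{equation*}
They lie in $A_{0}^{2}$, they have distinct nontrivial classes, and by (\ref{eq:count}) there are at least $\rho$ of them. The classes of the $\ell_{j}$ chosen so far are those of $z_{i-1}$ and $z_{i-1}z_{i+1}$; they are distinct and occur in this list. We complete the list of pairs to length $\rho$ by pairs $(0,\ell)$, where $\ell$ runs through monomials of the list whose class has not been used. This gives (D1) and (R2). It also gives (R4), since $|J|=\rho-(2m-4)\geqslant\lambda$.

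Finally, let
\begin{equation*}
g=z_{1}z_{m}^{2},\qquad h=1+z_{1}^{2}+z_{m}^{2}+\sum_{i=2}^{m-1}(z_{i}^{2}+z_{i}^{-2}).
\end{equation*}
Then (R3) is clear, and (D2) holds because $\ell_{1}=z_{1}$. For (D3), let $\nu\neq 0$, and let $s\leqslant 0$ be the minimum of $\nu$ on the monomials of $h$. If $s<0$, then $\nu(g)\geqslant 3s/2>2s$. If $s=0$, then $\nu(z_{i})=0$ for $1<i<m$, while $\nu(z_{1})$ and $\nu(z_{m})$ are nonnegative and not both zero. Thus $\nu(g)>0=2s$.
\end{proof}

\subsection{Cubics}

For $e=3$, every $\ell_{j}$ has to be the value of a single variable. We produce enough classes by a recursion in which each monomial serves as the coefficient for the next one.

\begin{proposition}\label{cubic}
If $e=3$, (\ref{eq:fano}) holds, and $d\leqslant 2^{r}+5r-1$, then some datum has a realisation of type $(d,3,r)$.
\end{proposition}

\begin{proof}
Let $m=r+1$ and $\rho=d-3r$. The assumptions on $d$ give
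\begin{equation*}
\frac{(r+1)(r+2)}{6}\leqslant\frac{r^{2}-r+4}{2}\leqslant\rho\leqslant 2^{r}+2r-1,
\end{equation*}
and in particular (R4). We rename the variables $z_{1},\ldots,z_{m}$ as $a,c,s_{1},\ldots,s_{r-1}$, and put $s_{0}=1$. Take
\begin{equation*}
\bar{y}_{i}=s_{i}^{-1}\quad(1\leqslant i\leqslant r-1),\qquad\bar{y}_{r}=c/a,
\end{equation*}
so that (R1) holds with $\mu_{i}=s_{i}$ and $\mu_{r}=a$. Define monomials $a_{0},\ldots,a_{2^{r}-1}$ by
\begin{equation*}
a_{0}=a,\qquad a_{n}a_{n+1}=cs_{\ord_{2}(n+1)},
\end{equation*}
where $\ord_{2}$ is the $2$-adic valuation. Note that $a_{1}=\bar{y}_{r}$. The classes of $cs_{0},\ldots,cs_{r-1}$ are linearly independent over $\bz/2$. The path in $(\bz/2)^{r}$ whose $n$-th step changes the coordinate of index $\ord_{2}(n)$, for $1\leqslant n<2^{r}$, visits every point once; this is the reflected Gray code. Hence the $a_{n}$ have distinct classes. In all of them, $a$ has odd exponent.

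Consider the following list of $2^{r}+2r-1$ pairs:
\begin{align*}
&(0,c);\\
&(cs_{i},s_{i}^{-1})\quad(1\leqslant i\leqslant r-1);\\
&(a_{n+1},a_{n})\quad(1\leqslant n\leqslant 2^{r}-2);\\
&(0,a_{0}),\quad(0,a_{2^{r}-1}),\quad(0,cs_{i})\quad(1\leqslant i\leqslant r-1).
\end{align*}
The second entries have distinct nontrivial classes, and $\ell_{j}\in A_{j-1}$ for every $j$. It remains to check (R2) for the pairs with $\bar{x}_{j}\neq 0$. In the second row, $\ell_{j}\bar{x}_{j}=c$ and $\ell_{j}\bar{x}_{j}^{2}=c^{2}s_{i}$. In the third row, $\ell_{j}\bar{x}_{j}=cs_{\ord_{2}(n+1)}$, and
\begin{equation*}
a_{n}a_{n+1}^{2}=\frac{(a_{n}a_{n+1})^{2}}{a_{n-1}a_{n}}\,a_{n-1}=
\begin{cases}
(cs_{i})\cdot s_{i}\cdot a_{n-1} & \text{for $n$ odd, } i=\ord_{2}(n+1),\\
c\cdot s_{i}^{-1}\cdot a_{n-1} & \text{for $n$ even, } i=\ord_{2}(n).
\end{cases}
\end{equation*}
In both cases this is a product of three elements of $A_{j-1}$. The first $\rho$ pairs of the list thus satisfy (D1) and (R2).

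Finally, let
\begin{equation*}
g=c,\qquad h=1+c+a+c/a+\sum_{i=1}^{r-1}(s_{i}+s_{i}^{-1}).
\end{equation*}
Conditions (D2) and (R3) are clear. For (D3), suppose that $2\nu(p)\geqslant\nu(c)$ for all monomials $p$ of $h$. Taking $p=1$ and $p=c$ gives $\nu(c)=0$. The other monomials then give $\nu(a)=\nu(s_{i})=0$, so that $\nu=0$.
\end{proof}

\begin{example}\label{sixfold}
For lines on a cubic sixfold, we can take
\begin{equation*}
f_{0}=b(ay-c)+t^{-18}cx_{1}^{2}+t^{-6}ax_{2}^{2}+t^{-2}yx_{3}^{2}+\varepsilon(1+c+a+y)^{2}-c.
\end{equation*}
This cubic has a double point at infinity, and the lines through it form an intersection of a quadric and a cubic. The variety $\W$ is a quadric surface bundle over a surface, of the kind studied in \cite{HPT}.
\end{example}

\section{Zero-cycles on $\F$}

\subsection{Lifting a plane}

Fix a datum with a realisation of type $(d,e,r)$, and put $L_{1}=\kappa((t))$. We now lift $\Pi_{w_{0}}$ to an $r$-plane on a generic hypersurface, without extending the residue field $\kappa$.

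By (\ref{eq:Phi}), Lemma \ref{point}, and Hensel's lemma in the variable $u_{1}$, there is an $L_{1}$-point $p=(\zeta,y^{0},x^{0})$ such that
\begin{equation*}
y_{i}^{0}=\bar{y}_{i}(\zeta),\qquad x_{j}^{0}=\bar{x}_{j}(\zeta)\quad(j\geqslant 2),\qquad\Phi(p)=0,\qquad\frac{\partial\Phi}{\partial x_{1}}(p)\neq 0,
\end{equation*}
and whose coordinates $(z,u)$ reduce to $w_{0}$ modulo $t$. Let $V_{n}\subset L_{1}[b_{1},\ldots,b_{r}]$ be the space of polynomials of degree at most $n$. A pair $(\eta,\xi)\in V_{1}^{r}\times V_{1}^{\rho}$ defines an affine $r$-plane
\begin{equation*}
\Lambda(\eta,\xi)=\{z=\zeta,\ y=y^{0}+\eta(b),\ x=x^{0}+\xi(b)\}\subset\ba^{d+1}_{L_{1}}.
\end{equation*}
A polynomial $f$ of degree at most $e$ vanishes on this plane if and only if $(\eta,\xi)$ is a zero of the polynomial map
\begin{equation*}
\sigma_{f}:V_{1}^{r}\times V_{1}^{\rho}\rightarrow V_{e},\qquad\sigma_{f}(\eta,\xi)=f(\zeta,y^{0}+\eta,x^{0}+\xi,b).
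\end{equation*}
We have $\sigma_{f_{0}}(0)=0$. We call a zero \emph{regular} if the differential at it is surjective. By the implicit function theorem over the complete field $L_{1}$, a regular zero persists, and stays regular, under $t$-adically small perturbations of the map.

\begin{lemma}\label{regular}
There are polynomials $f_{1}$ of degree at most $e$ over $K$ and regular zeros $(\eta,\xi)$ of $\sigma_{f_{1}}$, such that $f_{1}-f_{0}$ and $(\eta,\xi)$ are arbitrarily small.
\end{lemma}

\begin{proof}
Suppose first that $e\geqslant 4$. By (R4) and Theorem \ref{HL} in $r+1$ variables, there are polynomials $q_{j}\in k[b]$ of degree at most $e-1$, for $j\in J$, with $\sum q_{j}V_{1}=V_{e}$. Put
\begin{equation*}
f_{1}=f_{0}+\tau\sum_{j\in J}x_{j}q_{j}.
\end{equation*}
As $x_{j}^{0}=0$ for $j\in J$, we have $\sigma_{f_{1}}(0)=0$. The differential of $\sigma_{f_{1}}$ at $0$ is that of $\sigma_{f_{0}}$ plus $\tau$ times the surjection $(\eta,\xi)\mapsto\sum\xi_{j}q_{j}$. It is therefore surjective for all but finitely many $\tau$, and we take for $\tau$ a high power of $t$.

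Suppose now that $e=3$. By (R4) and Theorem \ref{HL} in $r$ variables, there are quadratic forms $q_{1},\ldots,q_{\rho}\in k[b]$ whose ideal contains all cubic forms. Put $f_{1}=f_{0}+\tau\sum_{j=1}^{\rho}x_{j}q_{j}$. Then
\begin{equation*}
\sigma_{f_{1}}(\tau\eta,\tau\xi)=\Phi(\zeta,y^{0}+\tau\eta,x^{0}+\tau\xi)+\tau\sum_{i}\mu_{i}(\zeta)b_{i}\eta_{i}+\tau\sum_{j}(x_{j}^{0}+\tau\xi_{j})q_{j}.
\end{equation*}
As a polynomial in $\tau$, this is divisible by $\tau$. The first summand contributes to the part of degree three in $b$ only through a multiple of $\tau^{3}$, so that this part is divisible by $\tau^{2}$. Let $\Sigma_{\tau}(\eta,\xi)$ be obtained by dividing the part of degree three in $b$ by $\tau^{2}$, and the rest by $\tau$. It depends polynomially on $\tau$, and
\begin{equation*}
\Sigma_{0}(\eta,\xi)=d\Phi_{p}(0,\eta,\xi)+\sum_{i}\mu_{i}(\zeta)b_{i}\eta_{i}+\sum_{j}x_{j}^{0}q_{j}+\sum_{j}(\xi_{j}-\xi_{j}(0))q_{j}.
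\end{equation*}
The affine-linear map $\Sigma_{0}$ is onto $V_{3}$. Indeed, we can successively adjust the terms of degree three by the linear part of $\xi$, those of degree two by the linear part of $\eta$, those of degree one by $\eta(0)$, and the constant term by $\xi_{1}(0)$. Hence $\Sigma_{0}$ has a regular zero, and for small $\tau$ the map $\Sigma_{\tau}$ has a regular zero $(\eta_{\tau},\xi_{\tau})$ close to it. If $\tau$ is a high power of $t$, then $(\tau\eta_{\tau},\tau\xi_{\tau})$ is a regular zero of $\sigma_{f_{1}}$, and it tends to $0$ with $\tau$.
\end{proof}

\begin{corollary}\label{lift}
There is a polynomial $f$ as in Proposition \ref{degeneration}, whose $\binom{d+1+e}{e}$ coefficients are algebraically independent over $\bq$, and an affine $r$-plane $\Lambda\subset\cu_{L_{1}}$ which specialises to $\Pi_{w_{0}}$.
\end{corollary}

\begin{proof}
Choose $f_{1}$ as in Lemma \ref{regular}, such that the coefficients of $f_{1}-f_{0}$ and of the regular zero have valuation greater than $en_{0}$. Since $k$ has infinite transcendence degree over $\bq$, there is a polynomial $\psi$ of degree $e$ over $k$ whose coefficients are algebraically independent over the field generated by $t$ and the coefficients of $f_{1}$. Let $f=f_{1}+t^{n}\psi$ with $n$ large. Then $\sigma_{f}$ has a zero $(\eta,\xi)$ whose coefficients have valuation greater than $2n_{0}$. In the coordinates (\ref{eq:subst}), the plane $\Lambda=\Lambda(\eta,\xi)$ is the graph of an affine-linear map $\beta\mapsto(z,u,v)$ with coefficients in $\kappa[[t]]$. Modulo $t$, this is the constant map $(w_{0},0)$.
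\end{proof}

\subsection{Proof of the main theorem}

\begin{theorem}\label{cycles}
Let $\X$ be a very general hypersurface of dimension $d$ and degree $e\geqslant 3$, and assume (\ref{eq:fano}). If $e=3$, assume also that $d\leqslant 2^{r}+5r-1$. Then there is a field extension $L/\bc$ and an $r$-plane $\Lambda\subset\X_{L}$ such that
\begin{equation*}
[\Lambda]-[\Lambda_{0}]\notin 2\CH_{r}(\X_{L})
\end{equation*}
for every complex $r$-plane $\Lambda_{0}\subset\X$.
\end{theorem}

\begin{proof}
By Propositions \ref{quartic} and \ref{cubic}, there is a datum with a realisation of type $(d,e,r)$. Take $f$ and $\Lambda$ as in Corollary \ref{lift}. Let $\Y\subset\bp^{d+1}_{K}$ be the hypersurface of degree $e$ defined by $f$. It contains $\cu_{K}$ as an open subset, and we write $\Lambda$ also for the closure of $\Lambda$ in $\Y_{L_{1}}$. Put
\begin{equation*}
K_{n}=k((t^{1/n})),\qquad L_{n}=\kappa((t^{1/n})),\qquad\overline{K}=\bigcup_{n}K_{n},\qquad L=\bigcup_{n}L_{n}.
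\end{equation*}
The field $\overline{K}$ is algebraically closed and has the cardinality of $\bc$. There is thus an isomorphism $\bc\simeq\overline{K}$ which takes the coefficients of $\X$ to those of $f$. We use it to identify $\X$ with $\Y_{\overline{K}}$, and to view $L$ as an extension of $\bc$.

Suppose that $[\Lambda]-[\Lambda_{0}]=2\gamma$ in $\CH_{r}(\Y_{L})$. For some $n$, the plane $\Lambda_{0}$ is defined over $K_{n}$, and the relation already holds over $L_{n}$. By Proposition \ref{degeneration}, the base change of $\cu$ to $\kappa[[t^{1/n}]]$ has special fibre $\W_{r,\kappa}$. Restriction, specialisation (\ref{eq:sp}), and Corollary \ref{theta} give a homomorphism
\begin{equation*}
\CH_{r}(\Y_{L_{n}})\rightarrow\CH_{r}(\cu_{L_{n}})\rightarrow\CH_{r}(\W_{r,\kappa})\xrightarrow{\theta}\H^{m}(\kappa).
\end{equation*}
It takes $2\gamma$ to zero. It also takes $[\Lambda_{0}]$ to zero: taking closures commutes with the flat base change from $k[[t^{1/n}]]$ to $\kappa[[t^{1/n}]]$, so that the specialisation of $[\Lambda_{0}]$ is defined over $k$. But it takes $[\Lambda]$ to $\theta(\Pi_{w_{0}})\neq 0$, a contradiction.
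\end{proof}

\begin{theorem}\label{main}
Let $\X$ be a very general hypersurface of dimension $d$ and degree $e\geqslant 3$, with $d\leqslant 2^{r}+5r-1$ if $e=3$. If $\F=\F_{r}(\X)$ has positive dimension, then $n\Delta_{\F}$ does not decompose for any odd $n$. In particular, $\F$ is neither stably nor retract rational, and it has no unirational parametrisation of odd degree.
\end{theorem}

\begin{proof}
By Theorem \ref{DM}, $\F$ is smooth and connected. Suppose that $n\Delta_{\F}$ decomposes, with $n$ odd. Then $\H^{0}(\omega_{\F})=0$ by Lemma \ref{diagonal} (i), and so (\ref{eq:canonical}) shows that (\ref{eq:fano}) holds. Let $\Lambda$ be as in Theorem \ref{cycles}, and let $\Lambda_{0}$ be a complex point of $\F$. By Lemma \ref{diagonal} (i) again, $n$ annihilates the difference of these two points in $\CH_{0}(\F_{L})$. The universal $r$-plane induces a homomorphism
\begin{equation*}
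\CH_{0}(\F_{L})\rightarrow\CH_{r}(\X_{L}),
\end{equation*}
and therefore $n([\Lambda]-[\Lambda_{0}])=0$ in $\CH_{r}(\X_{L})$. An element of odd order is divisible by $2$, which contradicts Theorem \ref{cycles}. The last assertion follows from Lemma \ref{diagonal} (ii) and (iii).
\end{proof}

\subsection{Further questions}

The only Fano schemes of very general hypersurfaces of degree at least three that remain undecided belong to cubics with $d\geqslant 2^{r}+5r$. The first of them is the scheme of lines on a cubic sevenfold. Our construction is more restrictive for cubics for the following reason. If $e=3$ and a homomorphism $\nu:\M\rightarrow\bz$ takes only the values $0$ and $1$ on $A_{j-1}$, then for $\bar{x}_{j}\neq 0$ condition (R2) gives
\begin{equation*}
0\leqslant\nu(\ell_{j})+2\nu(\bar{x}_{j})\leqslant 3,
\end{equation*}
so that $\nu$ takes only these values on $A_{j}$. Unlike in Proposition \ref{quartic}, the variables $x_{j}$ cannot remove a direction of lattice width one, and this task falls to the $r$ variables $y_{i}$. We expect that a different idea is needed for lines on cubics of large dimension.

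It would also be interesting to know whether the odd primes behave like $2$ in Theorem \ref{main} when $e$ is large, and whether the homomorphism $\theta$ for $r=1$ obstructs the stable rationality of the spaces of rational curves of every degree on $\X$.

\end{document}
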